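# Nevanlinna's problem on zeros and poles for orders greater than one, and charges on critical systems of rays

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nevanlinna's conjecture asserts that, among meromorphic functions of a given nonintegral order $\rho$, the Lindelöf function minimizes $\limsup\,(N(r,0)+N(r,\infty))/T(r)$. It is known for $\rho<1$. We prove it for all $\rho>1$ within an absolute distance of the integers, and for all large $\rho$ with $-1/6\le\rho-n\le1/3$ for some integer $n$. The latter orders form a set of density $1/2$. For the remaining orders we prove the conjectured bound up to an additive absolute constant in its denominator, which removes the factor $0.9$ from the Miles–Shea estimate as $\rho\to\infty$. The proof compares the Riesz charge with a charge on $2n$ rays and pays for the comparison by a logarithmic sum of genus $n$.

## 1. Introduction

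We use the notation of Nevanlinna theory from [3]. Throughout, $\rho$ is not an integer, $q=\lfloor\rho\rfloor$, $n$ is an integer nearest to $\rho$, and
$$\alpha:=|\rho-n|,\qquad \varkappa:=\alpha/\rho .$$
For a meromorphic function $f$ in $\mathbb C$ put
$$k(f):=\limsup_{r\to\infty}\frac{N(r,0,f)+N(r,\infty,f)}{T(r,f)} .$$

### 1.1. Earlier results

Nevanlinna [9] showed that $k(f)$ has a positive lower bound depending only on the nonintegral order of $f$, and asked for the best bound. Let $W_q$ be the Weierstrass primary factor of genus $q$. For the Lindelöf function $\prod_{j\ge1}W_q(z/j^{1/\rho})$ the quantity $k(f)$ equals
$$k_0(\rho):=\begin{cases}\dfrac{|\sin\pi\rho|}{q+|\sin\pi\rho|},& q<\rho\le q+\frac12,\\[2mm] \dfrac{|\sin\pi\rho|}{q+1},& q+\frac12<\rho<q+1.\end{cases}$$
Nevanlinna's conjecture is that $k(f)\ge k_0(\rho)$ for every $f$ of order $\rho$; see [3, Ch. 4] and [4, Ch. 1].

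**Edrei–Fuchs Theorem** [2]. *The conjecture is true for $0<\rho<1$.*

Hellerstein and Williamson [5] proved it for entire functions with negative zeros. For arbitrary zeros and poles and $\rho>1$, a bound of the correct order of magnitude was found in [1] and then improved as follows.

**Miles–Shea Theorem** [8]. *If $f$ has finite order $\rho>1$, then $k(f)\ge0.9\,|\sin\pi\rho|/(\rho+1)$.*

Their proof rests on a sharp $L^2$ estimate of $\ln|f|$ on circles. The factor $0.9\approx2\sqrt2/\pi$ is lost in passing to $L^1$. To our knowledge, the sharp bound has not been found for any nonintegral $\rho>1$.

### 1.2. The sharp bound for orders greater than one

Both theorems below are deduced in §2.3 from one inequality for charges.

**Theorem 1.** *There is an absolute constant $\varkappa_0>0$ with the following property. Let $\rho>1$, $\varkappa\le\varkappa_0$, and*
$$-\tfrac16\le\rho-n\le\tfrac13 .\tag{1.1}$$
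*Then $k(f)\ge k_0(\rho)$ for every meromorphic function $f$ of order $\rho$.*

**Theorem 2.** *There is an absolute constant $C$ such that every meromorphic function of nonintegral order $\rho>1$ satisfies*
$$k(f)\ge\frac{|\sin\pi\rho|}{\rho+C}.$$

An entire function of finite order satisfies $\sum_{a\in\mathbb C}\delta(a,f)\le\delta(0,f')=1-k(f')$ [3, Ch. 4]. Theorem 1 therefore also determines the largest deficiency sum.

**Corollary.** *For $\rho$ as in Theorem 1, every entire function of order $\rho$ satisfies $\sum_{a\in\mathbb C\cup\{\infty\}}\delta(a,f)\le2-k_0(\rho)$. The Lindelöf function gives equality.*

We do not prove the exact conjecture for orders outside Theorem 1, and we do not compute $\varkappa_0$.

The plan of the proof resembles that of Khabibullin and Salimova [6], who develop an idea of Malliavin and Rubel [7]. They pass from zeros to Riesz charges and sweep these, with a kernel of genus $1$, onto two rays. The complementary angles have the opening that is critical for order $1$, and the only obstruction is a logarithmic sum $\sum\operatorname{Re}(1/z_j)$.

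We use $2n$ rays, whose angles $\pi/n$ are almost critical for order $\rho$, and the sum $\sum\pm z_j^{-n}$. Our transfer to the rays is approximate. Its cost is controlled by the oscillation of the density of this sum, and the same oscillation lowers $T$ by a much larger amount. The use of Fourier coefficients of $\ln|f|$ in this problem goes back to [8].

## 2. Main results

### 2.1. Definitions and notation

From now on $\rho>1$ and $\varkappa\le1/4$. The letter $C$ denotes absolute constants, and any other dependence is shown by a subscript.

**2.1.1. Functions.** Write $z=e^{(x+iy)/\rho}$, where $x\in\mathbb R$ and $y\in\mathbb T:=\mathbb R/2\pi\rho\mathbb Z$. For $\xi\in\rho^{-1}\mathbb Z$ and $\omega\in\mathbb R$ put
$$v(x;\xi)=\int_{\mathbb T}v(x,y)e^{-i\xi y}dy,\qquad \hat v(\omega,\xi)=\int v(x;\xi)e^{-i\omega x}dx,\qquad s=1+i\omega .$$
A hat also denotes the transform of a function of one variable. On $\mathbb T$ we write $(v,w)=\int vw\,dy$ and $\|w\|_*^2=\int(w^2+w_y^2)\,dy$.

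The norm of $L^2(\mathbb R)$ is $\|\cdot\|$, and $\langle E\rangle_g:=\frac1{2\pi}\int E(\omega)|\hat g(\omega)|^2d\omega$. We use the seminorm
$$[g]^2:=\bigl\langle\omega^2/|s|^2\bigr\rangle_g=\tfrac14\int e^{-|t|}\|g(\cdot+t)-g\|^2dt,\qquad \|g(\cdot+t)-g\|\le(2+|t|)[g].\tag{2.1}$$

**2.1.2. The kernel of genus $q$.** Put $K(x,y)=\frac1{2\pi}e^{-x}\ln|W_q(z)|$. Then $\int_{\mathbb T}|K|\,dy\le C_\rho e^{-\varkappa|x|}$, and
$$K(x;\xi)=\begin{cases}e^{-x}\xi^{-1}\sinh(\xi x)\,\mathbf 1_{x>0},&|\xi|<1,\\-e^{-x-|\xi x|}/(2|\xi|),&|\xi|>1,\end{cases}\qquad \hat K=\frac1{s^2-\xi^2}.\tag{2.2}$$
The Lindelöf function corresponds to
$$U(y):=\int K(x,y)\,dx=\frac{\cos(|y|-\pi\rho)}{2\sin\pi\rho}\qquad(|y|\le\pi\rho).$$
Its amplitude is $A:=1/(2\sin\pi\alpha)$. Direct integration gives
$$L:=\int_{\mathbb T}|U|\,dy=\frac2{k_0(\rho)}-1\ge\frac1{C\varkappa}.\tag{2.3}$$
Let $\phi=\operatorname{sgn}U$. Almost everywhere $\phi(y+\frac\pi2)+\phi(y-\frac\pi2)=2\cdot\mathbf 1_{|y|<\pi\alpha}$. Hence, unless $\xi$ is an odd integer,
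$$\hat\phi(\xi)=\frac{2\sin\pi\alpha\xi}{\xi\cos(\pi\xi/2)}.\tag{2.4}$$
For other real $\xi$ we take (2.2) and (2.4) as definitions, wherever they make sense.

**2.1.3. Charges.** We consider charges $\sigma=\sum\varsigma_ja_j\delta_{(x_j,y_j)}$ with $\varsigma_j=\pm1$, $a_j>0$ and $\sum a_j<\infty$. Put
$$|\sigma|=\sum a_j\delta_{(x_j,y_j)},\qquad a=\sum a_j\delta_{x_j},\qquad p(x)=x^+e^{-x},\qquad\psi(x)=\tfrac14e^{x/4}\mathbf 1_{x<0},$$
and
$$v=K*\sigma,\qquad\tau(x)=\int_{\mathbb T}|v(x,y)|\,dy,\qquad b=p*a,\qquad B=\tfrac12(b+\psi*b).$$
Thus $B=\chi*a$, where $\chi=\frac12(p+\psi*p)$ is a probability density with mean zero.

The function $\psi*p$ equals $\frac4{25}e^{x/4}$ for $x<0$ and $(\frac x5+\frac4{25})e^{-x}$ for $x>0$. Therefore
$$|B'|\le CB,\qquad a([x-5,x+5])\le CB(x).\tag{2.5}$$
Also $b\le2B$ and $\|B\|\le\|b\|$. Since $|\hat\psi|^2=1/(1+16\omega^2)$,
$$\int B(b-B)\,dx=\tfrac14\bigl(\|b\|^2-\|\psi*b\|^2\bigr)\ge\tfrac14[b]^2.\tag{2.6}$$

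### 2.2. Statement of the main theorem

**Main Theorem.** *There are absolute constants $\varkappa_0>0$ and $C$ such that, for $\varkappa\le\varkappa_0$ and every charge $\sigma$ as above,*
$$\int B\tau\,dx\le L'\int Bb\,dx.\tag{2.7}$$
*Here $L'=L$ if (1.1) holds, and $L'=L+C$ otherwise.*

The proof occupies §§3–7.

### 2.3. Derivation of Theorems 1 and 2

We show that (2.7) implies $k(f)\ge2/(L'+1)$. By (2.3) this gives Theorem 1, and also Theorem 2 when $\varkappa\le\varkappa_0$. If $\varkappa>\varkappa_0$, then $\rho$ is bounded and Theorem 2 follows from the Miles–Shea Theorem.

Let $z_j=e^{(x_j+iy_j)/\rho}$ be the nonzero zeros ($\varsigma_j=1$) and poles ($\varsigma_j=-1$) of $f$, and put $a_j=e^{-x_j}$. The total mass may be infinite, but $v,\tau,b$ are defined. By Hadamard's theorem, with $r^\rho=e^x\to\infty$,
$$\ln|f|=2\pi e^xv+O(r^q),\qquad N(r,0)+N(r,\infty)=\rho^{-1}e^xb(x)+O(\ln r).$$
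The first main theorem then gives $2T(r)=\rho^{-1}e^x(\tau+b)+O(r^q)$.

Suppose that $k(f)<2/(L'+1)$. Then $\tau\ge L''b-R$ on $\mathbb R$ for some $L''>L'$. Here $R\ge0$ is bounded, vanishes near $-\infty$, and is $O(e^{-\varkappa x})$ at $+\infty$.

For $0<\varepsilon\le\varkappa/4$ put $\Lambda(x)=e^{-\varepsilon|x-X|}$ and $\tilde\sigma=\Lambda\sigma$. This charge has finite mass, because $f$ has order $\rho$. We have $|\Lambda(x)-\Lambda(t)|\le\Lambda(t)(e^{\varepsilon|x-t|}-1)$, so
$$|\Lambda\tau-\tilde\tau|+|\Lambda b-\tilde b|\le C_\rho\varepsilon\,e^{-\varkappa|\cdot|/2}*\tilde a\le C_\rho\varepsilon\,e^{-\varkappa|\cdot|/2}*\tilde b .$$
Moreover, $\|\Lambda R\|\le C_fe^{-\varepsilon X}$ and $\|\tilde b\|\ge C^{-1}a([X,X+1])$.

The quantity $e^{\varepsilon X}a([X,X+1])$ is unbounded, since otherwise $f$ would have order less than $\rho$. So we can choose $X$ with $\|\Lambda R\|\le\varepsilon\|\tilde b\|$. Then $\tilde\tau\ge L''\tilde b-\tilde R$, where $\|\tilde R\|\le C_f\varepsilon\|\tilde b\|$. Applying (2.7) to $\tilde\sigma$ gives
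$$\tfrac12(L''-L')\|\tilde b\|^2\le(L''-L')\int\tilde B\tilde b\,dx\le C_f\varepsilon\|\tilde b\|^2 .$$
This is impossible for small $\varepsilon$. ∎

## 3. Characteristics of a charge

Under truncation of $\sigma$, the functions $\tau,b,B$ converge in $L^2$. We may therefore assume that $\sigma$ has finitely many atoms, numbered so that $x_1\le x_2\le\dots$

### 3.1. Redistribution of mass along the radii

Divide $\mathbb R$ into consecutive intervals $I_j$ with $\int_{I_j}B=a_j$. For $t\in I_j$ put $X(t)=x_j$, $Y(t)=y_j$ and $\varsigma(t)=\varsigma_j$. Then $\sigma$ is the image of $\varsigma B\,dt$ under $t\mapsto(X(t),Y(t))$. Let $\sigma^\#$ be the image of the same charge under $t\mapsto(t,Y(t))$. Its Fourier coefficients in $y$ are
$$\beta_\xi=B\nu_\xi,\qquad\text{where}\quad\nu_\xi=\varsigma e^{-i\xi Y}.$$
We have $\beta_{-\xi}=\overline{\beta_\xi}$ and
$$|\beta_\xi(t)-\beta_\xi(x)|^2=(B(t)-B(x))^2+B(t)B(x)|\nu_\xi(t)-\nu_\xi(x)|^2.\tag{3.1}$$

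Define $t_x\in[-\infty,\infty]$ by $\int_{-\infty}^{t_x}B=a((-\infty,x])$, and put
$$F(x)=\int_x^{t_x}B\,dt,\qquad F_\xi(x)=\int_x^{t_x}\beta_\xi\,dt .$$
Then $F'=a-B$, and $F_\xi'$ is the $\xi$-th coefficient of $\sigma-\sigma^\#$. The tails of $\chi$ are at most $C\chi$, and $|1-\hat\chi|\le C\omega^2/|s|^2$. Since $\hat a=s^2\hat b$, it follows that
$$|F_\xi|\le|F|\le CB,\qquad|\hat F|\le C|\omega||\hat b|.\tag{3.2}$$

For $i\in\mathbb Z$ let $h_i$ be the supremum of $|F|/B$ on $[i-2,i+3]$. Call a point $x\in[i,i+1)$ *$h$-regular* if $h_i\le h$. For $h$ below an absolute constant, (2.5) gives
$$|t_{x'}-x'|\le Ch\le\tfrac12\qquad\text{if $x$ is $h$-regular and }|x'-x|\le2.\tag{3.3}$$

**Lemma 3.1.** *For $0<h\le1$,*
$$\sum_{h_i>h}B(i)^2\le Ch^{-5}[b]^2 .$$
*Consequently $\sum_ih_i^6B(i)^2\le C[b]^2$.*

*Proof.* Let $h_i>h$. Since $F'\ge-B$, there is an interval of length $\ell=h/C$ in $[i-3,i+4]$ on which $F$ has constant sign and $|F|\ge hB(i)/C$.

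Let $g_h$ be the uniform probability density on $[0,\ell/2]$. The integral of $|g_h*F|^2$ over $[i-3,i+4]$ is then at least $h^3B(i)^2/C$. On the other hand, $|\hat g_h|\le C/(h|s|)$, so $\|g_h*F\|\le Ch^{-1}[b]$ by (3.2). This proves the first assertion. The second follows by summing over dyadic $h$, since $h_i\le C$. ∎

**Lemma 3.2.** *For small $h$ and all $\xi$,*
$$\langle|s|^{-2}\rangle_{F_\xi}^{1/2}\le Ch[\beta_\xi]+C_h[b].$$

*Proof.* Let $g=e^{-x}\mathbf 1_{[0,1]}$. Then $|\hat g|$ is comparable to $1/|s|$, so it suffices to estimate $\|g*F_\xi\|$.

At an $h$-regular point $x$, write $\nu_\xi(t)=\nu_\xi(x)+(\nu_\xi(t)-\nu_\xi(x))$ in the definition of $F_\xi$. By (3.3), Fubini's theorem and (3.1),
$$|g*F_\xi(x)|\le|g*F(x)|+Ch\int_{x-2}^{x+2}|\beta_\xi(t)-\beta_\xi(x)|\,dt .$$
At the other points $|g*F_\xi|\le CB$. Now use (3.2), (2.1) and Lemma 3.1. ∎

### 3.2. The logarithmic sum of genus $n$

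Put $\xi_0=n/\rho$, so that $|1-\xi_0|=\varkappa$. For the charge of §2.3, the sum $\sum\varsigma_jz_j^{-n}$ over an annulus is the integral of $e^{(1-\xi_0)x-i\xi_0y}$ against $\sigma$. Thus $\beta_{\xi_0}$ is the normalized density of this sum after redistribution. Its phase $\nu_{\xi_0}$ is constant exactly when the charge lies on $2n$ equally spaced rays, with alternating signs. We measure its oscillation by
$$P:=[\beta_{\xi_0}].$$

Let $\Xi=\{m/\rho:0\le m<2n\}\subset[0,2]$. Every frequency has a unique form $\xi^j:=\xi+2j\xi_0$ with $\xi\in\Xi$ and $j\in\mathbb Z$. Put
$$D(\omega,\xi)=\frac1{s^2-\xi^2}-\frac1{1-\xi^2}=\frac{1-s^2}{(s^2-\xi^2)(1-\xi^2)},\qquad d_\xi=|1-\xi| .$$
Then
$$\frac{|\omega|}{|s|}+\frac{|\omega|}{|s^2-\xi^2|}\le Cd_\xi|D(\omega,\xi)|\qquad(0\le\xi\le2).\tag{3.4}$$
For $\xi\in\Xi$ define
$$S_\xi=\langle|D(\cdot,\xi)|^2\rangle_{\beta_\xi}^{1/2},\qquad V_\xi=d_\xi S_\xi+P,\qquad\mathcal S=\varkappa\sum_{\xi\in\Xi}S_\xi^2 .$$
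Finally, for any frequency $\xi$ let $H_\xi(t)=\|\beta_\xi(\cdot+t)-\beta_\xi\|$.

**Lemma 3.3.** *For $\xi\in\Xi$, $j\in\mathbb Z$ and $0<d\le1$,*
$$P^2\le C\varkappa\mathcal S,\qquad|H_{\xi^j}-H_\xi|\le2|j|H_{\xi_0},\tag{3.5}$$
$$[\beta_{\xi^j}]\le C(1+|j|)V_\xi,\qquad|\hat\phi(\xi^j)|+\alpha\le C(1+|j|)\frac{\alpha}{d_\xi},\tag{3.6}$$
$$\varkappa\sum_{\xi\in\Xi,\ d_\xi\le d}\frac{V_\xi^2}{d_\xi}\le C(d+\sqrt\varkappa)\mathcal S,\qquad\varkappa\sum_{\xi\in\Xi}\frac{V_\xi}{d_\xi}\le C\sqrt{\mathcal S}.\tag{3.7}$$

*Proof.* By (3.4), $[\beta_\xi]\le Cd_\xi S_\xi$. The case $\xi=\xi_0$ gives the bound for $P$.

Since $\nu_{\xi^j}=\nu_\xi\nu_{\xi_0}^{2j}$, the moduli of the increments of $\nu_{\xi^j}$ and $\nu_\xi$ differ by at most $2|j|$ times the modulus of the increment of $\nu_{\xi_0}$. With (3.1) and the triangle inequality this gives the second part of (3.5). The first part of (3.6) then follows from (2.1).

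If $d_\xi\ge4|j|\varkappa$, then $\xi^j$ is at distance at least $d_\xi/2$ from the odd integers, and (2.4) gives the second part of (3.6). Otherwise use $|\hat\phi|\le2\pi\rho=2\pi\alpha/\varkappa$.

Finally,
$$\varkappa\sum_{\xi\in\Xi}d_\xi^{-1}\le1+C\alpha\ln2\rho\le C\varkappa^{-1/2},\qquad\varkappa\sum_{\xi\in\Xi}S_\xi\le(2n\varkappa\mathcal S)^{1/2}\le C\sqrt{\mathcal S}.$$
Together with the bound for $P$, these give (3.7). ∎

## 4. Classical balayage from small discs

Let $m$ be a smooth radial probability density supported in the disc of radius $\varepsilon\le1/20$ of the $(x,y)$-plane. Put
$$\Pi=e^{-x}m,\qquad K_1=K*\Pi,\qquad K_2=K-K_1,\qquad U_i=\int K_i\,dx .$$
Passing from $K$ to $K_1$ sweeps each atom onto small concentric circles. By the mean value property,
$$|K_2(x,y)|\le C\ln^+\frac\varepsilon{|x+iy|}.\tag{4.1}$$
The equation $((\partial_x+1)^2+\partial_y^2)K_2=\delta_0-\Pi$ holds in the plane. Hence the identities $\hat K_2=(1-\hat\Pi)\hat K$ and $\hat K_1=\hat\Pi\hat K$ extend to all real $\xi\ne\pm1$.

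Put $D_i(\omega,\xi)=\hat K_i(\omega,\xi)-\hat K_i(0,\xi)$, so that $D=D_1+D_2$. The kernels $K_i(\cdot\,;\xi)$ are real. By (2.2) and (4.1), $K_2(\cdot\,;\xi)$ is supported in $[-\varepsilon,\varepsilon]$ and has $L^1$ norm at most $C\min(\varepsilon^2,\xi^{-2})$. For $|\xi|\ge3/2$ we have $\int(1+x^2)|K_1(x;\xi)|\,dx\le C_\varepsilon|\xi|^{-10}$. Therefore
$$\frac{|s|}{|\omega|}|D_2|+\frac{|s|^2}{\omega^2}|\operatorname{Re}D_2|\le C\min(\varepsilon^2,\xi^{-2}),\tag{4.2}$$
$$\frac{|s|}{|\omega|}|D_1|+\frac{|s|^2}{\omega^2}|\operatorname{Re}D_1|\le C_\varepsilon|\xi|^{-10}\qquad(|\xi|\ge3/2).\tag{4.3}$$

On the circle with abscissa $x$ we compare $v$ with a rotated Lindelöf profile. Put
$$U_x=\varsigma(x)\,U(\cdot-Y(x)),\qquad\phi_x=\operatorname{sgn}U_x .$$
Then $v-BU_x=w_1+w_2+w_3$, where
$$w_1=K_1*\sigma^\#-B\varsigma\,U_1(\cdot-Y),\qquad w_2=K_1*(\sigma-\sigma^\#),\qquad w_3=K_2*\sigma-B\varsigma\,U_2(\cdot-Y).$$
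Here $B,\varsigma,Y$ are evaluated at $x$. We have
$$\hat w_1=D_1\hat\beta_\xi,\qquad\hat w_2=\frac{i\omega\,\hat\Pi\,\hat F_\xi}{s^2-\xi^2},\qquad\int_{\mathbb T}|w_3|\,dy\le CB.\tag{4.4}$$

Fix $\gamma=0.635$ and $\gamma_1=0.636<2/\pi$, and define $\lambda>0$ by $\gamma=(1-2\lambda)\gamma_1$.

**Lemma 4.1.** *For small $h$,*
$$I_2:=\int\Bigl(B\,(\phi_x,w_2)+\frac{\gamma}{\lambda A}\|w_2\|_*^2\Bigr)dx\le C_\varepsilon h\,\mathcal S+C_{\varepsilon,h}[b]^2 .$$

*Proof.* We have $|\hat\Pi|\le C_\varepsilon|s|^{-1}(1+|\xi|)^{-10}$ and $|\omega|\le|s^2-\xi^2|$. By conjugation it suffices to sum over the frequencies $\xi^j$ with $j\ge0$. For these, (3.4) when $j=0$ and (3.6) when $j\ge1$ give
$$\bigl\langle\omega^2/|s^2-(\xi^j)^2|^2\bigr\rangle_{\beta_{\xi^j}}^{1/2}\le C(1+j)V_\xi .$$
Apply Parseval's identity, the Cauchy–Schwarz inequality, Lemma 3.2 and (3.6), and sum over $j$. Since $1/A\le C\alpha$, we obtain
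$$I_2\le C_\varepsilon\varkappa\sum_{\xi\in\Xi}\Bigl(\frac{V_\xi}{d_\xi}\bigl(hV_\xi+C_h[b]\bigr)+\bigl(hV_\xi+C_h[b]\bigr)^2\Bigr).$$
By (3.7) this is at most $C_\varepsilon h\mathcal S+C_{\varepsilon,h}(\sqrt{\mathcal S}\,[b]+[b]^2)$. The lemma follows. ∎

**Lemma 4.2.** *Suppose that (1.1) holds and that $\varepsilon$ is below an absolute constant. Then*
$$I_3:=\int B\Bigl((\phi_x,w_3)+2\int_{\mathbb T}\bigl(|w_3|-\lambda B|U_x|\bigr)^+dy\Bigr)dx\le C_\varepsilon\bigl(P^2+[b]^2\bigr).$$

*Proof.* Let $\iota=\operatorname{sgn}(\rho-n)$. We can write
$$U(y)=\iota A\cos(\xi_0|y|-\vartheta),\qquad\vartheta=\pi(\rho-n)\Bigl(1-\frac{|y|}{\pi\rho}\Bigr),\qquad|\vartheta|\le\frac\pi3 .$$
Call $t$ *good for $x$* if $|\nu_{\xi_0}(t)-\nu_{\xi_0}(x)|\le1/10$, and *bad* otherwise. For good $t$, including $t=x$,
$$\iota\varsigma(t)U_x(y)\ge A\cos\frac{5\pi}{12}\ge\frac18\qquad\text{when }|y-Y(t)|\le\varepsilon.\tag{4.5}$$

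Let $M(x)$ be the integral of $B$ over the bad $t$ with $|X(t)-x|\le\varepsilon$. Choose a small $h=h(\varepsilon)$ with $h\ln(1/h)\le\varepsilon$. At $h$-regular points these $t$ satisfy $|t-x|\le1$, by (3.3). At the other points $M\le CB$. Hence (3.1) and Lemma 3.1 give
$$\int BM\,dx\le100\int_{-1}^1H_{\xi_0}^2\,dt+C_\varepsilon[b]^2\le C_\varepsilon(P^2+[b]^2).\tag{4.6}$$
In the formula
$$K_2*\sigma(x,y)=\int K_2(x-X(t),y-Y(t))\,\varsigma(t)B(t)\,dt,$$
the bad $t$ contribute at most $CM(x)$ in the norm of $L^1(\mathbb T)$.

*The linear term.* Put $k_2=K_2(\cdot\,;0)$. By (4.5),
$$(\phi_x,w_3)=\iota\bigl(k_2*a-\hat k_2(0)B\bigr)+O(M).$$
The integral of $B$ times the expression in parentheses equals
$$\Bigl\langle|s|^4\operatorname{Re}\bigl(\overline{\hat\chi}\,(\hat k_2-\hat k_2(0)\hat\chi)\bigr)\Bigr\rangle_b .$$
This multiplier is even and vanishes at $0$, and its second derivative is uniformly bounded on $[-1,1]$. It is bounded on $\mathbb R$, because $\hat\chi$ and $\hat k_2$ are $O(|s|^{-2})$. So the integral is $O([b]^2)$.

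*The nonlinear term.* Points that are not $h$-regular contribute at most $C_\varepsilon[b]^2$, by (4.4) and Lemma 3.1.

Let $x\in[i,i+1)$ be $h$-regular. For $t\le1$ we have $a([x-t,x+t])\le CB(x)(t+h_i)$. Split the logarithm in (4.1) at the radius $h_i^3$. This gives
$$|K_2|*|\sigma|\le C\int_{h_i^3}^\varepsilon a([x-t,x+t])\frac{dt}t+CZ_i\le C\varepsilon B+CZ_i,\qquad Z_i:=\ln^+\frac{h_i^3}{|\cdot|}*|\sigma| .$$
Also $|U_2|\le C\varepsilon$.

After the bad $t$ are removed, $w_3$ is supported where $|U_x|\ge1/8$, by (4.5). For small $\varepsilon$ it follows that
$$\int_{\mathbb T}\bigl(|w_3|-\lambda B|U_x|\bigr)^+dy\le CM(x)+C\int_{\mathbb T}Z_i\,dy .$$
The integral of $Z_i$ over $[i,i+1)\times\mathbb T$ is at most $Ch_i^6B(i)$. Lemma 3.1 and (4.6) complete the proof. ∎

## 5. Transfer to a critical system of rays

### 5.1. Angles of exactly critical opening

Consider a charge with alternating signs on rays separated by the angle $\pi/\rho$, that is, by the distance $\pi$ in $y$. Its Fourier coefficients have period $2$ in $\xi$. For such a charge the relevant multipliers can be summed exactly.

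**Lemma 5.1.** *Let $\xi$ be real and not an odd integer, and put $\xi_{(j)}=\xi+2j$. Then*
$$\sum_{j\in\mathbb Z}\hat\phi(\xi_{(j)})\operatorname{Re}D(\omega,\xi_{(j)})\le-\frac2{\pi A}\,\Sigma,\qquad\Sigma:=\sum_{j\in\mathbb Z}(1+\xi_{(j)}^2)\,|D(\omega,\xi_{(j)})|^2.\tag{5.1}$$

*Proof.* Put
$$\zeta=\frac{\pi\omega}2,\qquad\mu=\cos\frac{\pi\xi}2,\qquad\theta=\frac{\mu^2\cosh^2\zeta}{\mu^2+\sinh^2\zeta}.$$
Expand the function
$$\sin\tfrac{\pi s}2\cos\tfrac{\pi\xi}2\cos st+i\cos\tfrac{\pi s}2\sin\tfrac{\pi\xi}2\sin st$$
on $|t|\le\pi/2$ in the basis $e^{i\xi_{(j)}t}$. The coefficients are $2(-1)^js(\mu^2+\sinh^2\zeta)/\bigl(\pi(s^2-\xi_{(j)}^2)\bigr)$. Taking even parts, we get
$$\sum_j\frac{(-1)^j\cos\xi_{(j)}t}{s^2-\xi_{(j)}^2}=\frac{\pi\theta\cos st}{2\mu s\cosh\zeta},\qquad|t|\le\frac\pi2.\tag{5.2}$$

By (2.4), $\hat\phi(\xi_{(j)})=2(-1)^j\mu^{-1}\int_0^{\pi\alpha}\cos\xi_{(j)}t\,dt$. We use (5.2) at $\omega$ and at $0$. The left side of (5.1) becomes
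$$-\frac{\pi\sin\pi\alpha}{\mu^2}(1-\theta\ell),\qquad\ell=\int_0^{\pi\alpha}\frac{\cos t\cosh\omega t-\omega\sin t\sinh\omega t}{(1+\omega^2)\cosh\zeta\,\sin\pi\alpha}\,dt .$$
Since $\cosh u-1\le u\sinh u$ and $t\le\tan t$, the numerator is at most $\cos t$. Thus
$$\ell\le\frac1{(1+\omega^2)\cosh\zeta}.$$

It remains to compute $\Sigma$, and we may assume $\omega\ne0$. Partial fractions in $\xi^2$ give
$$(1+\xi^2)|D|^2=\frac{1+\xi^2}{(1-\xi^2)^2}+\frac{R_0}{1-\xi^2}+2\operatorname{Re}\frac R{s^2-\xi^2},\qquad R=\frac{i(1+s^2)}\omega\Bigl(\frac14-\frac1{1+s}\Bigr),$$
where $R_0$ does not depend on $\xi$.

Summed over the $\xi_{(j)}$, the first term gives $\pi^2/(4\mu^2)$. Formula (5.2) at $t=\pi/2$ gives
$$\sum_j\frac1{s^2-\xi_{(j)}^2}=-\frac{i\pi\theta\tanh\zeta}{2s\mu^2}.$$
In particular $\sum_j(1-\xi_{(j)}^2)^{-1}=0$. Hence
$$\Sigma=\frac{\pi^2}{4\mu^2}(1-\theta\ell_*),\qquad\ell_*=\frac{\tanh\zeta}\zeta\Bigl(\frac32+\frac3{2(1+\omega^2)}-\frac8{4+\omega^2}\Bigr).$$
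The expression in parentheses equals
$$\frac1{1+\omega^2}+\frac{3\omega^4}{2(1+\omega^2)(4+\omega^2)}.$$
Since also $\zeta^{-1}\tanh\zeta\ge1/\cosh\zeta$, we have $\ell_*\ge\ell$. This proves (5.1). ∎

### 5.2. Arbitrary charges

**Proposition 5.2.** *There is an absolute constant $\eta>0$ with the following property. If $\varepsilon$ is below an absolute constant and $\varkappa$ is small enough in terms of $\varepsilon$, then*
$$I_1:=\int\Bigl(B\,(\phi_x,w_1)+\frac{\gamma_1}A\|w_1\|_*^2\Bigr)dx\le-\eta\,\mathcal S .$$

*Proof.* By Parseval's identity and (4.4),
$$I_1=\frac1{2\pi\rho}\sum_{\xi\in\Xi}\sum_{j\in\mathbb Z}\langle E_1(\cdot,\xi^j)\rangle_{\beta_{\xi^j}},\qquad E_1:=\hat\phi\operatorname{Re}D_1+\frac{\gamma_1}A(1+\xi^2)|D_1|^2.\tag{5.3}$$
Let $E$ be the same expression with $D$ in place of $D_1$.

*Step 1: two inequalities for the multiplier.* We claim that there are absolute constants $\eta_1,d_0>0$ such that, for small $\varepsilon$,
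$$\sum_jE_1(\omega,\xi+2j)\le-\eta_1\alpha|D(\omega,\xi)|^2\qquad(0\le\xi\le2,\ \xi\ne1),\tag{5.4}$$
$$E_1(\omega,\pm\xi)\le-\eta_1\alpha|D(\omega,\xi)|^2\qquad(0<d_\xi\le d_0).\tag{5.5}$$

Lemma 5.1 gives $\sum_jE(\omega,\xi+2j)\le-(2/\pi-\gamma_1)\Sigma/A$. By (4.2), the sums of $|\operatorname{Re}D_2|$ and of $(1+\xi^2)|D_2|^2$ over the points $\xi+2j$ are at most $C\varepsilon\omega^2/|s|^2$. At these points $|\hat\phi|\le C\alpha/d_\xi$. The Cauchy–Schwarz inequality and (3.4) now yield $\sum_j|E_1-E|\le C\sqrt\varepsilon\,\alpha\Sigma$. This proves (5.4).

For (5.5) we use the relations
$$\frac{\operatorname{Re}D}{1-\xi^2}=-|D|^2\Bigl(1-\frac{1-\xi^2}{4+\omega^2}\Bigr),\qquad\hat\phi(\xi)=\frac{4+O(d_\xi)}{\pi A(1-\xi^2)}.$$
They give
$$E=-\frac2A\Bigl(\frac2\pi-\gamma_1+O(d_\xi)\Bigr)|D|^2 .$$
As before, $|E_1-E|\le C\sqrt\varepsilon\,\alpha|D|^2$, and (5.5) follows.

*Step 2: negligible terms.* Take $J\ge2$ and $0<d\le d_0/2$. Remove from (5.3) all terms with $|j|>J$, and all terms with $d_\xi\le d$ and $j\ne0,-1$. By (4.3), (3.6) and (3.7), their total is at most
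$$C_\varepsilon(J^{-1}+d+\sqrt\varkappa)\,\mathcal S .$$

*Step 3: the classes with $d_\xi\le d$.* For small $\varkappa$, inequality (5.5) applies to both remaining terms. The term $j=-1$ is nonpositive. The term $j=0$ contributes at most $-\eta_1\varkappa S_\xi^2/(2\pi)$.

*Step 4: the classes with $d_\xi>d$.* In this step $C'$ may depend on $\varepsilon,d,J$. For small $\varkappa$ and $|j|\le J$, every $\xi'$ between $\xi^j$ and $\xi+2j$ is at distance at least $d/2$ from the odd integers.

The multiplier $E_1(\cdot,\xi')$ vanishes at $\omega=0$ and is a linear combination of $1$, $\operatorname{Re}\hat K_1$ and $|\hat K_1|^2$. So (2.2) and (2.4) give
$$E_1(\omega,\xi')=\int(1-\cos\omega t)\,e(t,\xi')\,dt,\qquad\int(1+t^2)\bigl(|e|+|\partial_{\xi'}e|\bigr)dt\le C'\alpha .$$
In particular $\langle E_1(\cdot,\xi')\rangle_{\beta_\xi}=\frac12\int e\,H_\xi^2\,dt$.

We now make three changes in (5.3).

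1. We replace $\beta_{\xi^j}$ by $\beta_\xi$. This is the transfer to the rays. By (3.5) and (2.1), each bracket $\langle\cdot\rangle$ changes by at most $C'\alpha PV_\xi$. By (3.7), the total error is at most $C'P\sqrt{\mathcal S}\le C'\sqrt\varkappa\,\mathcal S$.
2. We replace the argument $\xi^j$ of $E_1$ by $\xi+2j$. Since $|\xi^j-\xi-2j|\le2J\varkappa$, the total error is at most $C'\varkappa\mathcal S$.
3. We add the terms $E_1(\cdot,\xi+2j)$ with $|j|>J$. By (4.3) and (3.4), the total error is at most $C_\varepsilon J^{-1}\mathcal S$.

After these changes (5.4) applies. Combining the four steps, we get
$$I_1\le\Bigl(-\frac{\eta_1}{2\pi}+C_\varepsilon(J^{-1}+d)+C'\sqrt\varkappa\Bigr)\mathcal S .$$
It remains to choose first $J$ and $d$, and then $\varkappa$. ∎

## 6. A quadratic majorant at the Lindelöf profile

**Proposition 6.1.** *If (1.1) holds, then for all $c>0$ and all real $w\in H^1(\mathbb T)$,*
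$$2\int_{\mathbb T}(-\phi w-c|U|)^+dy\le\frac\gamma{cA}\|w\|_*^2.\tag{6.1}$$
*Without (1.1), the same is true when the left integral is taken over $\pi\le|y|\le\pi\rho$.*

*Proof.* By homogeneity assume $cA=1$. Cut $\mathbb T$ at $0$ and at the points where $|U|=A$. We prove the inequality on each arc separately. Under (1.1), up to translation, reflection and sign, there are two kinds of arcs:

- (a) $(-l,\pi/2)$ with $\pi/3\le l\le\pi/2$, on which $cU=\sin y$;
- (b) $(0,l)$ with $l\le\pi/3$, on which $cU=\cos y$.

Without (1.1), all arcs except the two adjacent to $0$ are still of kind (a), and those two are shorter than $\pi$. We shall use the elementary bound
$$2(|w|-u)^+\le\frac{w^2}{2u}\qquad(u>0).\tag{6.2}$$

*Arcs of kind (b).* Let $Q=1/(2\cos y)$. Its mean $\bar Q$ over $(0,l)$ is at most $\frac3{2\pi}\ln(2+\sqrt3)<0.6289$. The function $g(y)=\int_0^y(\bar Q-Q)$ vanishes at both ends, and
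$$0\le g(y)\le0.6289\,y-\tfrac12\ln(\sec y+\tan y)<0.06 .$$
Indeed, the middle expression has its maximum $0.058\ldots$ at $\sec y=1.2578$. Integration by parts gives
$$\int Qw^2=\bar Q\int w^2+2\int gww'\le\Bigl(0.6289+\frac{0.0036}\gamma\Bigr)\int w^2+\gamma\int w'^2 .$$
The first coefficient is less than $\gamma$, so (6.2) gives the claim.

*Arcs of kind (a).* On $(-l,-\pi/3)$ use (6.2) and $1/\sqrt3<\gamma$. There remains the interval $(-\pi/3,\pi/2)$.

Let $G>0$ be the Neumann Green function of $1-d^2/dy^2$ on this interval, and let $\Omega$ be the set where $-\phi w>|\sin y|$. For $g=-\phi\mathbf 1_\Omega$ we have
$$2\int gw-\gamma\int(w^2+w'^2)\le\gamma^{-1}\iint G(t,y)g(t)g(y)\,dt\,dy .$$
The two sides of $0$ interact with a negative sign. After a reflection of the negative side, it is therefore enough to prove
$$\mathcal F(\Omega):=\gamma\int_\Omega\sin y\,dy-\tfrac12\iint_{\Omega\times\Omega}G\ \ge\ 0\qquad\text{for }\Omega\subset(0,l_2).\tag{6.3}$$
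Here $(l_1,l_2)$ is $(\pi/3,\pi/2)$ or $(\pi/2,\pi/3)$, and
$$G(t,y)=\frac{\cosh(l_1+t)\cosh(l_2-y)}{\sinh(5\pi/6)}\qquad(t\le y).$$

Put
$$\Psi(y)=\gamma\sin y-\int_0^yG(t,y)\,dt=\gamma\sin y-\frac12-\frac{\sinh(2y+l_1-l_2)-2\sinh l_1\cosh(l_2-y)}{2\sinh(5\pi/6)} .$$
We have $\Psi'''<0$ on $(0,l_2)$, $\Psi(0)=0$, $\Psi'(0)>0.04$ and $\Psi(l_2)<0$. Thus $\Psi$ first increases and then decreases, is concave where it decreases, and has one zero $y_1$ in $(0,l_2)$. Moreover,
$$\mathcal F(\Omega)=\int_\Omega\Psi+\iint_{0<t<y,\ t\notin\Omega,\ y\in\Omega}G(t,y)\,dt\,dy .$$

Let
$$u=\int_\Omega\Psi^-,\qquad r=\frac{\cosh l_1}{|\Psi(l_2)|\sinh(5\pi/6)} .$$
The set $\Omega\cap(y_1,l_2)$ has measure at least $u/|\Psi(l_2)|$. Each $t<y_1$ therefore contributes $\Psi(t)$ if $t\in\Omega$, and at least $ru$ otherwise. Hence
$$\mathcal F(\Omega)\ge\int_0^{y_1}\min(\Psi,ru)\,dt-u .$$
The right side is concave in $u$ and vanishes at $u=0$. It suffices to show that it is nonnegative for one value $u\ge\int_0^{l_2}\Psi^-$.

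For $(l_1,l_2)=(\pi/3,\pi/2)$, the formula for $\Psi$ gives
$$\Psi(0.3)>0.034,\quad\Psi(1.2)>0.05,\quad\Psi(1.3)>0.01,\quad\Psi(l_2)>-0.182,\quad r>1.28 .$$
By concavity, $\int\Psi^-\le\frac12(\frac\pi2-1.3)\cdot0.182<0.025$. For $u=0.025$ the integral of the minimum is at least $0.9\cdot0.032>u$.

For $(l_1,l_2)=(\pi/2,\pi/3)$, it gives
$$\Psi(l_2)>-0.113,\qquad r>3.2,\qquad\int_0^{l_2}\Psi>0.004,\qquad\int_0^{0.8}\Psi>0.016 .$$
The values of $\Psi$ at $0.4$, $0.5$, $0.6$ are $0.0300\ldots$, $0.0335\ldots$, $0.0314\ldots$, and $\Psi''(0.4)<0$. Hence $\max\Psi<0.04$. Take $u=\int\Psi^+$, which exceeds both $\int\Psi^-$ and $0.016$. Then $ru>\max\Psi$, so the integral of the minimum equals $u$.

This proves (6.3) and the proposition. ∎

## 7. Proof of the main theorem

Fix an absolute $\varepsilon$ that is admissible in Lemma 4.2 and in Proposition 5.2. Then fix $h$ so that the coefficient of $\mathcal S$ in Lemma 4.1 is at most $\eta/2$. From now on all constants are absolute.

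Put $w=w_1+w_2+w_3$. Since $|v|=\phi_xv+2(-\phi_xv)^+$,
$$\tau=LB+(\phi_x,w)+2\int_{\mathbb T}\bigl(-\phi_xw-B|U_x|\bigr)^+dy.\tag{7.1}$$
In the last integral we split $B=(1-2\lambda)B+\lambda B+\lambda B$ and assign the three parts to $w_1,w_2,w_3$, using the subadditivity of $t\mapsto t^+$.

### 7.1. Orders satisfying (1.1)

Apply Proposition 6.1, after a rotation and a change of sign, to $w_1$ with $c=(1-2\lambda)B$ and to $w_2$ with $c=\lambda B$. Multiply (7.1) by $B$ and integrate. This gives
$$\int B\tau\,dx\le L\|B\|^2+I_1+I_2+I_3 .$$
By Proposition 5.2, Lemmas 4.1 and 4.2, and (3.5),
$$I_1+I_2+I_3\le\Bigl(-\frac\eta2+C\varkappa\Bigr)\mathcal S+C[b]^2 .$$
By (2.6), it follows that
$$\int B\tau\,dx\le L\int Bb\,dx-\Bigl(\frac\eta2-C\varkappa\Bigr)\mathcal S-\Bigl(\frac L4-C\Bigr)[b]^2 .$$
In view of (2.3), both expressions in parentheses are positive when $\varkappa$ is below an absolute constant. This is (2.7) with $L'=L$.

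### 7.2. The remaining orders

Now $\alpha>1/6$. We bound the contribution of $w_3$ by (4.4). We use Proposition 6.1 outside the arc $|y-Y(x)|<\pi$, and on this arc we estimate $w_1$ and $w_2$ by their suprema. Thus
$$\int B\tau\,dx\le(L+C)\|B\|^2+I_1+I_2+C\|B\|\,\Bigl\|\sup_y\bigl(|w_1|+|w_2|\bigr)\Bigr\| .$$

By (4.2)–(4.4) and (3.2), the sum $\|w_1(\cdot\,;\xi)\|+\|w_2(\cdot\,;\xi)\|$ is at most $S_\xi+C\|B\|$ for $\xi\in\Xi$, and at most $C\xi^{-10}\|B\|$ for $\xi\ge2\xi_0$. Summing the Fourier series and using $1/\rho\le6\varkappa$, we obtain
$$\Bigl\|\sup_y\bigl(|w_1|+|w_2|\bigr)\Bigr\|\le C\bigl(\sqrt{\mathcal S}+\|B\|\bigr).$$

Proposition 5.2 and Lemma 4.1 do not require (1.1). Since $[b]\le2\|B\|$, they give $I_1+I_2\le-\frac\eta2\mathcal S+C\|B\|^2$. The term $C\|B\|\sqrt{\mathcal S}$ is at most $\frac\eta2\mathcal S+C\|B\|^2$. Therefore, by (2.6),
$$\int B\tau\,dx\le(L+C)\|B\|^2\le(L+C)\int Bb\,dx .$$
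The main theorem is proved. ∎

## References

1. A. Edrei, W. H. J. Fuchs, *On the growth of meromorphic functions with several deficient values*, Trans. Amer. Math. Soc. **93** (1959), 292–328.
2. A. Edrei, W. H. J. Fuchs, *The deficiencies of meromorphic functions of order less than one*, Duke Math. J. **27** (1960), 233–249.
3. W. K. Hayman, *Meromorphic Functions*, Clarendon Press, Oxford, 1964.
4. W. K. Hayman, E. F. Lingham, *Research Problems in Function Theory (New Edition)*, arXiv:1809.07200.
5. S. Hellerstein, J. Williamson, *Entire functions with negative zeros and a problem of R. Nevanlinna*, J. Analyse Math. **22** (1969), 233–267.
6. B. N. Khabibullin, A. E. Salimova, *Generalization and development of the Malliavin–Rubel theorem on small entire functions of exponential type with given zeros*, arXiv:2005.05781.
7. P. Malliavin, L. A. Rubel, *On small entire functions of exponential type with given zeros*, Bull. Soc. Math. France **89** (1961), 175–206.
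8. J. Miles, D. F. Shea, *An extremal problem in value-distribution theory*, Quart. J. Math. Oxford (2) **24** (1973), 377–383.
9. R. Nevanlinna, *Le théorème de Picard–Borel et la théorie des fonctions méromorphes*, Gauthier-Villars, Paris, 1929.
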